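# Blow-up of the symplectic Calabi–Yau equation along a pseudoholomorphic lamination

Claude

*Autonomous unpublished manuscript*

ABSTRACT: Donaldson proposed to pass from tamed to compatible symplectic forms in dimension 4 by extending Yau's estimates for the Calabi–Yau equation. The known reductions of his conjecture ask for a bound on a scalar potential. This article constructs a closed, smooth, almost Kähler 4-manifold with a sequence of cohomologous compatible forms whose volume forms are bounded above and below, and whose potentials diverge in $L^1$. Thus Yau's $C^0$ estimate and Tian's exponential estimate have no almost Kähler analog. A variant gives a tamed Lipschitz almost complex structure and a smooth volume form for which the equation has an unbounded solution and no bounded one. The singular set is a lamination by pseudoholomorphic curves with a Cantor transversal. The conjecture with both data smooth is not settled here.

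# 1. Introduction

Let $(X,\Omega)$ be a closed symplectic 4-manifold and let $J$ be an almost complex structure tamed by $\Omega$. Donaldson [D] asked whether $J$ is compatible with some symplectic form. Taubes [Ta] proved this for generic $J$ when $b^{2+}=1$, and the recent preprint [O] proves it in general. Donaldson's own plan was to find a canonical compatible form by prescribing a volume form $\sigma$ and solving

$$\omega^2=\sigma,\qquad d\omega=0,\qquad \omega \text{ compatible with } J,\qquad [\omega]=[\Omega]. \tag{1.1}$$

He conjectured that solutions obey a priori bounds in terms of $\Omega$, $J$ and $\sigma$, as they do in Yau's theorem [Y]. The survey [TW1] describes the consequences.

The general results on this conjecture concern the *almost Kähler potential* of $\omega$. This is the function $\varphi$ determined by

$$\omega\wedge dd^c\varphi=2\,\omega\wedge(\omega-\Omega),\qquad \sup_X\varphi=0, \tag{1.2}$$

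where $d^cf=-df\circ J$. Weinkove [We] reduced the estimates to a bound on $\sup|\varphi|$ when $\Omega$ is compatible. Tosatti, Weinkove and Yau [TWY] reduced them to a bound on $\int e^{-\alpha\varphi}\Omega^2$ for some $\alpha>0$. The later articles [TW2] and [GP] reduce them to $L^p$ and $L^1$ bounds on $\varphi$; see also [To].

When $\Omega$ is Kähler, the exponential integral is bounded for small $\alpha$ with no hypothesis on $\sigma$ [Ti], and $\sup|\varphi|$ is bounded in terms of $\sup(\sigma/\Omega^2)$ [Y]. An almost Kähler version of either fact would prove Donaldson's conjecture (see Remark 1.1 of [TWY] and the question in the introduction to [WZZZ]). Both versions are false.

**Theorem 1**: *There exist a closed, connected symplectic 4-manifold $(X,\Omega)$, a smooth $\Omega$-compatible almost complex structure $J$, and a sequence $\{\omega_n\}$ of smooth $J$-compatible symplectic forms in the class $[\Omega]$ with the following properties. Write $\omega_n^2=e^{F_n}\Omega^2$ and let $\varphi_n$ be the potential of $\omega_n$.*

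- *The functions $F_n$ are uniformly bounded. Moreover, $|\nabla^jF_n|\le c_j|\omega_n|^j$ pointwise for each $j$, with $c_j$ independent of $n$.*
- *$\int_X|\varphi_n|\,\Omega^2\to\infty$. Hence $\sup|\varphi_n|\to\infty$, and $\int_Xe^{-\alpha\varphi_n}\Omega^2\to\infty$ for every $\alpha>0$.*
- *There is a compact set $K$ such that $\{\omega_n\}$ converges smoothly on $X-K$ and $|\omega_n|\to\infty$ on $K$. This set is a union of $J$-holomorphic curves. Its Hausdorff dimension is $2+1/k$, where $k$ can be any sufficiently large integer.*

The lack of smoothness can be moved from the limiting volume form to the almost complex structure.

**Theorem 2**: *The same $(X,\Omega)$ has an $\Omega$-tamed Lipschitz almost complex structure $J'$, smooth on $X-K$, and a smooth volume form $\sigma$ with $\int\sigma=\int\Omega^2$, such that the following hold.*

- *The $(J',\sigma)$ version of (1.1) has a solution $\omega'\in L^1$. It is smooth on $X-K$, and $|\omega'|$ is comparable to $\operatorname{dist}(\cdot,K)^{-1}$.*
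- *It has no bounded solution. This remains true if the class of the solution may differ from $[\Omega]$ by any class with non-negative square.*

These theorems fall short of refuting Donaldson's conjecture, which takes both $J$ and $\sigma$ to be smooth. The derivatives of $F_n$ are unbounded in Theorem 1, and $J'$ is only Lipschitz in Theorem 2. What the theorems show is that a bound on $\varphi$ cannot come from the cohomology class and the size of the volume form, as it does in Kähler geometry. They also show that a bound on $\omega$ must use more than one derivative of $J$ or some additional structure.

Here is the mechanism. The area of a closed pseudoholomorphic curve is fixed by $[\Omega]$. The leaves of $K$ are instead infinite trees of pairs of pants, and a positive area form on them is exact near $K$. Their area can therefore be shrunk within a fixed class. To keep the volume form bounded below, the transverse part of $\omega$ must then grow as the inverse distance to $K$. The main task is to do this with closed forms of type 1-1. Section 2 obtains such forms from a fourth order scalar potential, and Section 3 finds a suitable potential for a Cantor set of leaves.

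The non-integrability of $J$ is essential. The domain $W$ constructed below has strictly pseudoconvex boundary, and it has no closed curves because it carries an exact compatible form. It has no strictly plurisubharmonic function, by the maximum principle on the leaves of $K$. A complex surface with the first two properties is Stein [G].

Several ingredients have precedents. The single leaf solution in Section 3a is a non-integrable relative of Błocki's Pogorelov-type example [B]. Mooney [Mo] found local solutions of the real Monge–Ampère equation that are singular along Cantor families of lines. The gluing in Section 4a follows Hirsch's foliation [Hi]. Convex domains built from hyperbolic dynamics appear in [Mi] and [Hu]. The uniqueness argument in Section 1c is from [D].

Section 1a states three propositions about a neighborhood of $K$, and Sections 1b and 1c deduce the theorems. Section 4 proves the propositions using Sections 2 and 3.

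Two conventions are used throughout. The symbol $c_0$ is a constant, greater than 1 and independent of $n$, which may change from line to line. For functions or real 1-1 forms, $\alpha\asymp\beta$ means $c_0^{-1}\beta\le\alpha\le c_0\beta$.

### a) The neighborhood of K

**Proposition 1.1**: *Let $k$ be a sufficiently large integer. There is an open 4-manifold $U$ with a smooth almost complex structure $J$, a continuous function $\phi\ge0$, and smooth non-negative 1-1 forms $\mathfrak f$ and $\mathfrak v$ with $\mathfrak f^2=\mathfrak v^2=0$ and $\mathfrak f+\mathfrak v>0$, such that:*

- *The set $K=\phi^{-1}(0)$ is a compact union of $J$-holomorphic curves with Hausdorff dimension $2+1/k$. For small $x$, the set $\{\phi\le x\}$ is compact, its volume is at most $c_0x^{2-1/k}$, and $\phi\asymp\operatorname{dist}(\cdot,K)$ on it.*
- *The function $\phi$ is smooth on $U-K$. There, $(dd^c\phi)^{1,1}\asymp\phi^{-1}\mathfrak f+\phi\,\mathfrak v$ and $d\phi\wedge d^c\phi\le c_0(\mathfrak f+\phi^2\mathfrak v)$.*
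- *There is a smooth 1-form $\lambda$ on $U-K$ such that $\omega_\infty=d\lambda$ has type 1-1 and $\omega_\infty\asymp\phi^{-1}\mathfrak f+\phi\,\mathfrak v$.*

Fix a small $\kappa>0$ such that $2\kappa$ is a regular value of $\phi$ and $W=\{\phi\le2\kappa\}$ is compact. Set $\delta=2^{-k}$ and $\phi_n=\phi+\delta^n$.

**Proposition 1.2**: *For each large $n$ there is a smooth 1-form $\lambda_n$ on $U$ with the following properties.*

- *$\lambda_n=\lambda$ where $\phi\ge\kappa$, and $\lambda_n\to\lambda$ smoothly on compact subsets of $U-K$.*
- *The form $\omega_n=d\lambda_n$ has type 1-1, and $\omega_n\asymp\phi_n^{-1}\mathfrak f+\phi_n\mathfrak v$.*
- *The $j$'th derivatives of $\log(\omega_n^2/\mathfrak f\wedge\mathfrak v)$ are bounded on $W$ by $c_j\phi_n^{-j}$.*

**Proposition 1.3**: *For each small $\kappa'\in(0,\kappa)$ there is a Lipschitz almost complex structure $J'$ on $U$ and a 1-form $\lambda'$ on $U-K$, both smooth on $U-K$, with the following properties. The constant $c_0$ is independent of $\kappa'$.*

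- *$J'=J$ and $\lambda'=\lambda$ where $\phi\ge\kappa'$. Also $|J'-J|\le c_0\kappa'$.*
- *The form $\omega'=d\lambda'$ is symplectic and $J'$-compatible on $U-K$. On $W-K$, one has $|\lambda'|\le c_0$ and $|\omega'|\asymp\phi^{-1}$.*
- *The form $\omega'^2$ extends over $K$ as a smooth volume form, and $\int_W\omega'^2=\int_W\omega_\infty^2$.*

### b) The proof of Theorem 1

*Part 1*: The function $\phi$ is strictly plurisubharmonic near $\partial W$. The $J$-invariant tangent planes of $\partial W$ therefore form a positive contact structure. Fix a large $n_0$; then $\omega_{n_0}$ is positive on these planes.

A theorem of Eliashberg [El] and Etnyre [Et] says that a compact symplectic 4-manifold embeds symplectically in a closed one if its symplectic form is positive on a positive contact structure on its boundary. Embed $(W,\omega_{n_0})$ in this way. Let $(X,\Omega)$ be a component of the result that meets $K$, and discard the parts of $W$ and $K$ in other components. Extend $J$ from $W$ to an $\Omega$-compatible structure on $X$.

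Extend $\omega_\infty$ and each $\omega_n$ by $\Omega$ outside $W$. Each $\omega_n$ is then a smooth $J$-compatible symplectic form. It is cohomologous to $\Omega$ because $\lambda_n-\lambda_{n_0}$ has support in the interior of $W$. The square of $\phi_n^{-1}\mathfrak f+\phi_n\mathfrak v$ is $2\mathfrak f\wedge\mathfrak v$, so Proposition 1.2 gives

$$\omega_n^2\asymp\Omega^2,\qquad |\omega_n|\asymp\phi_n^{-1},\qquad \omega_n\wedge\Omega\asymp\phi_n^{-1}\Omega^2\qquad\text{on }W. \tag{1.3}$$

The first and third bullets of the theorem follow from (1.3) and Propositions 1.1 and 1.2.

*Part 2*: Choose a smooth $\beta_n:[0,\infty)\to[0,1]$ that is supported in $[\delta^n,\kappa]$, equals 1 on $[2\delta^n,\kappa/2]$, and obeys $|x\beta_n'(x)|\le c_0$. Define

$$\psi_n=\int_\phi^\infty\beta_n(x)\,\frac{dx}{x}$$

on $W$, and extend it by zero. This is a smooth function on $X$, and $\psi_n\ge c_0^{-1}n$ on $K$ when $n$ is large.

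The second bullet of Proposition 1.1 bounds $\pm(dd^c\psi_n)^{1,1}$ by $c_0\phi^{-1}(\phi^{-1}\mathfrak f+\phi\mathfrak v)$. This form vanishes where $\phi\le\delta^n$. By (1.3), there is thus a constant $c_*$, independent of $n$, with

$$|\omega_n\wedge dd^c\psi_n|\le c_*\,\omega_n\wedge\Omega .$$

Let $x_n$ be a point where $\varphi_n-c_*^{-1}\psi_n$ has its minimum. At $x_n$, equation (1.2) gives

$$0\le\omega_n\wedge dd^c(\varphi_n-c_*^{-1}\psi_n)\le2\omega_n^2-\omega_n\wedge\Omega .$$

By (1.3), the distance from $x_n$ to $K$ is at least $c_0^{-1}$ when $n$ is large. In particular $\psi_n(x_n)\le c_0$. Comparing with the value at a point of $K$, and using $\varphi_n\le0$, gives

$$-\varphi_n(x_n)\ge c_0^{-1}n-c_0 .$$

On a ball of radius $c_0^{-1}$ about $x_n$, equation (1.2) is uniformly elliptic with uniformly smooth coefficients and bounded right side. The Harnack inequality for the non-negative function $-\varphi_n$ gives $-\varphi_n\ge c_0^{-1}n-c_0$ on the ball of half that radius. Hence $\int|\varphi_n|\Omega^2\ge c_0^{-1}n-c_0$. The claim about $e^{-\alpha\varphi_n}$ follows from Jensen's inequality. ∎

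### c) The proof of Theorem 2

Take $\kappa'$ so small that $\Omega$ tames $J'$. Extend $J'$ by $J$ and $\omega'$ by $\Omega$ outside $W$, and let $\sigma$ be the smooth extension of $\omega'^2$. Dominated convergence gives

$$\int\sigma=\int\omega_\infty^2=\lim_n\int\omega_n^2=\int\Omega^2 .$$

The volume bound in Proposition 1.1 implies that $\omega'$ is in $L^1$. It also supplies functions that vanish near $K$, equal 1 outside an arbitrarily small neighborhood of $K$, and have gradients with arbitrarily small $L^1$ norm. Since $\lambda'$ is bounded, the identity $\omega'-\Omega=d(\lambda'-\lambda_{n_0})$ therefore holds on $X$ in the sense of distributions. So $\omega'$ is closed and lies in the class $[\Omega]$. This proves the first bullet.

Now let $\omega''$ be a bounded, closed form that is $J'$-compatible with $\omega''^2=\sigma$ almost everywhere. Its eigenvalues with respect to $\omega'$ have the form $\mu$ and $\mu^{-1}$, so $\omega'\wedge\omega''=\frac12(\mu+\mu^{-1})\sigma$. Approximating $\omega'$ in $L^1$ by smooth closed forms in its class shows that $\int\omega'\wedge\omega''=[\Omega]\cdot[\omega'']$. Also $[\omega'']^2=\int\sigma=[\Omega]^2$. Hence

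$$([\omega'']-[\Omega])^2=\int_X(2-\mu-\mu^{-1})\,\sigma .$$

If the left side is non-negative, then $\mu=1$ and $\omega''=\omega'$ almost everywhere. This is impossible, since $\omega'$ is unbounded. ∎

# 2. Closed 1-1 forms from a fourth order potential

### a) The potential

Let $S$ be a Riemann surface with local holomorphic coordinate $z$ and Hodge star $*$, and let $a$ be a smooth real function on $S$. Write the coordinate on $\mathbb C$ as $w=s+it$, and set

$$\Delta=\partial_s^2+\partial_t^2,\qquad E=t\,\partial_t,\qquad \vartheta=dt+2t\,da .$$

Define $J$ on $S\times\mathbb C$ by declaring $dz$ and $ds+i\vartheta$ to have type $(1,0)$. The projection to $S$ is pseudoholomorphic, and $S\times\{w\}$ is a $J$-holomorphic curve when $w$ is real.

A form is *horizontal* if it is a $w$-dependent form on $S$. For a function $f$, set $Df=d_Sf-2(Ef)\,da$, so that $df=Df+f_s\,ds+f_t\,\vartheta$. Extend $D$ to horizontal 1-forms by $D(f\beta)=Df\wedge\beta+f\,d\beta$ when $\beta$ is a 1-form on $S$.

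The real 1-1 forms are those of the form

$$\langle A,\mathfrak m,\mathfrak h\rangle=A\,ds\wedge\vartheta+\mathfrak m\wedge ds+*\mathfrak m\wedge\vartheta+\mathfrak h ,$$

where $A$ is a function, $\mathfrak m$ is a horizontal 1-form and $\mathfrak h$ is a horizontal 2-form. The square of this form is $2(A\mathfrak h-\mathfrak m\wedge*\mathfrak m)\wedge ds\wedge\vartheta$. The form is positive exactly when $A>0$ and $A\mathfrak h>\mathfrak m\wedge*\mathfrak m$.

Given a function $V$ on an open set in $S\times\mathbb C$, define

$$\lambda[V]=d^c(\Delta V)+2(V_{tt}-V_{ss})*da-4V_{st}\,da . \tag{2.1}$$

This depends only on the second $w$-derivatives of $V$.

**Lemma 2.1**: *Set $u=\Delta V$ and $\mathfrak p=Du+2(V_{tt}-V_{ss})\,da$. Then $d\lambda[V]$ has type 1-1, and*

$$d\lambda[V]=\big\langle \Delta u,\ -*\mathfrak p_s-\mathfrak p_t,\ D(*\mathfrak p-4V_{st}\,da)\big\rangle ,$$

$$(dd^cu)^{1,1}=\big\langle \Delta u,\ -*\partial_s(Du-u\,da)-\partial_t(Du+u\,da),\ D*Du\big\rangle .$$

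*Proof of Lemma 2.1*: One has $d^cu=*Du+u_s\vartheta-u_t\,ds$. Also $d\vartheta=-2\,da\wedge\vartheta$ and $D(u_t)=\partial_t(Du)+2u_t\,da$. For any horizontal 1-form $\eta$ it follows that

$$d(\eta+u_s\vartheta-u_t\,ds)=\Delta u\,ds\wedge\vartheta+\mathfrak m_1\wedge ds+\mathfrak m_2\wedge\vartheta+D\eta ,$$

where

$$\mathfrak m_1=-\eta_s-\partial_t(Du+2u\,da),\qquad \mathfrak m_2=-\eta_t+\partial_s(Du-2u\,da).$$

The 1-1 part of this form is $\langle\Delta u,\frac12(\mathfrak m_1-*\mathfrak m_2),D\eta\rangle$. Taking $\eta=*Du$ gives the second formula.

For the first, take $\eta=*\mathfrak p-4V_{st}\,da$. Since $Du+2u\,da=\mathfrak p+4V_{ss}\,da$ and $Du-2u\,da=\mathfrak p-4V_{tt}\,da$, the explicit third derivatives of $V$ cancel. What remains is $\mathfrak m_1=-*\mathfrak p_s-\mathfrak p_t$ and $\mathfrak m_2=\mathfrak p_s-*\mathfrak p_t=*\mathfrak m_1$. ∎

### b) Separation of variables

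Suppose now that $a=k\log y$ with $y$ a positive harmonic function. Then

$$d*da=-k^{-1}da\wedge*da . \tag{2.2}$$

For $A,h\in\mathbb R$ and $b\in\mathbb R^2$, let $[A,b,h]$ denote the quadratic form

$$(\xi,\xi_0)\mapsto A|\xi|^2+2\xi_0\,b\cdot\xi+h\,\xi_0^2$$

on $\mathbb R^2\times\mathbb R$. Associate to it the 1-1 form $\langle A,\,-b_1*da-b_2\,da,\ h\,da\wedge*da\rangle$. This assignment is linear, and it sends non-negative quadratic forms to non-negative 1-1 forms.

Given a function $v$ of $w$ alone, set $u=\Delta v$ and

$$\begin{aligned} p&=(1-2E)u+2(v_{tt}-v_{ss}),\\ Q(v)&=[\Delta u,\ \nabla p,\ (1-2E)p],\\ R(v)&=[\Delta u,\ (-2\partial_sEu,\ 2\partial_t(1-E)u),\ (1-2E)^2u]. \end{aligned}\tag{2.3}$$

**Lemma 2.2**: *The forms $e^{-a}d\lambda[e^av]$ and $e^{-a}(dd^c(e^au))^{1,1}$ are associated respectively to*

$$Q(v)-k^{-1}[0,0,p]\qquad\text{and}\qquad R(v)-k^{-1}[0,0,(1-2E)u].$$

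*Proof of Lemma 2.2*: If $f$ depends only on $w$, then $D(e^af)=e^a(1-2E)f\,da$. Thus $\mathfrak p=e^ap\,da$ and $D(e^av_{st}\,da)=0$. Substitute these and (2.2) in Lemma 2.1. ∎

# 3. The planar potential

Let $Z\subset\mathbb R$ be compact and let $\mathrm d$ denote the distance to $Z$ in $\mathbb C$. Note that $|t|\le\mathrm d$. A smooth function $v$ on $\mathbb C-Z$ is *admissible with constant $c$* if

$$|\nabla^jv|\le c\,\mathrm d^{3-j}\ \ (j=2,3,4),\qquad \Delta v\ge c^{-1}\mathrm d,\qquad Q(v),\,R(v)\ge c^{-1}[\mathrm d^{-1},0,\mathrm d]. \tag{3.1}$$

These conditions are unchanged by adding an affine function to $v$. They are also unchanged by replacing $(v,Z)$ with $(\ell^3\,v\circ f^{-1},f(Z))$, where $f(w)=\ell w+w_0$ with $\ell>0$ and $w_0$ real.

### a) One leaf

Write $w=re^{i\gamma}$ and set $v_\circ=r^3/3$. Then

$$u=3r,\qquad \Delta u=3/r,\qquad p=r\cos2\gamma,\qquad (1-2E)p=r(1+\sin^22\gamma).$$

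Identify $\mathbb R^2$ with $\mathbb C$ and set

$$\zeta=r\nabla p=\tfrac32\bar w-\tfrac12re^{3i\gamma}. \tag{3.2}$$

Then $|\nabla p|^2=1+3\sin^22\gamma$. The middle entry of $R(v_\circ)$ has norm $3|\sin2\gamma|$, and its last entry is $3r(1+\sin^22\gamma)$. Completing squares gives

$$Q(v_\circ)(\xi,1)=\frac3r\Big|\xi+\frac\zeta3\Big|^2+\frac{2r}3,\qquad \min_\xi R(v_\circ)(\xi,1)=3r . \tag{3.3}$$

By homogeneity, $v_\circ$ is admissible for $Z=\{0\}$.

### b) Two leaves

**Lemma 3.1**: *There is an admissible function for $Z=\{1,-1\}$.*

*Proof of Lemma 3.1*: Set $r_\pm=|w\mp1|$ and $L=\frac12(r_++r_-)$. Then $L\ge1$, with equality exactly on the segment $[-1,1]$. Define

$$v_*=v_\circ(w-1)+v_\circ(w+1)-(2s^2+t^2).$$

*Step 1*: The Hessian of $v_\circ$ at $\pm2$ equals that of $2s^2+t^2$. So the Hessian of $v_*$ vanishes at $\pm1$, and $v_*$ obeys the derivative bounds in (3.1).

For the quadratic term, $Q=[0,0,2]$ and $R=[0,0,6]$. By (3.3),

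$$\Delta v_*=6(L-1),\qquad R(v_*)(\xi,1)\ge6(L-1).$$

Let $\zeta_\pm$ be the values of (3.2) at $w\mp1$. Minimizing the sum of two squares in (3.3) gives

$$\min_\xi Q(v_*)(\xi,1)=\frac{|\zeta_+-\zeta_-|^2}{6L}+\frac{4L}3-2 .$$

This is positive if $L\ge3$. Formula (3.2) gives $|\zeta_+-\zeta_-|\ge3-L$. So when $L\le3$ the minimum is at least

$$\frac{(3-L)^2}{6L}+\frac{4L}3-2=\frac{3(L-1)^2}{2L}.$$

The first entries of $Q(v_*)$ and $R(v_*)$ are positive. Thus both forms are non-negative everywhere and positive definite off the segment.

On the real axis, the last entries of $Q(v)$ and $R(v)$ are $3v_{tt}-v_{ss}$ and $\Delta v$ for any $v$. Both vanish on the open segment when $v=v_*$. So at those points the null space of each form is the line $\xi=0$.

*Step 2*: Take compactly supported functions $\chi_\pm$ that equal 1 near $\pm1$ and 0 near $\mp1$. Take $\chi_0\ge0$ with compact support in $\mathbb C-\{\pm1\}$, equal to 1 on all of the segment except very near its ends. Set

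$$v'=\chi_+\,v_\circ(w-1)+\chi_-\,v_\circ(w+1)+N\chi_0\,t^2 .$$

If $N$ is large, then $3v'_{tt}-v'_{ss}$ and $\Delta v'$ are positive on the open segment.

Consider $v_*+\varepsilon v'$ for small $\varepsilon>0$. Near $\pm1$, its versions of $\Delta v$, $Q$ and $R$ are at least $\varepsilon$ times those of $v_\circ(w\mp1)$, so (3.1) holds there. For large $r$ the function is $2v_\circ$ plus a term whose $j$'th derivatives are $O(r^{2-j})$, so (3.1) holds there too.

The remaining region is compact. On it, $Q(v_*)\ge0$, and $Q(v')$ is positive on the non-zero null vectors of $Q(v_*)$. Hence $Q(v_*+\varepsilon v')$ is positive definite when $\varepsilon$ is small. The same argument applies to $R$ and to $\Delta v$. ∎

**Lemma 3.2**: *There are numbers $w_0\in(0,\frac12]$ and $r_0\in(0,\frac14w_0]$, affine functions $l_\pm$, and an admissible function $\hat v$ for $Z=\{\pm w_0\}$ such that*

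- *$\hat v=v_\circ$ where $|w|\ge1$;*
- *$\hat v=v_\circ(w\mp w_0)+l_\pm$ where $|w\mp w_0|\le r_0$.*

*Proof of Lemma 3.2*: Let $v$ come from Lemma 3.1. Near $1$ there is an affine function $l$ with $|\nabla^j(v-l)|\le c_0r_+^{3-j}$ for $0\le j\le4$. Replace $v$ there by

$$l+\chi\,(v-l)+(1-\chi)\,v_\circ(w-1),$$

where $\chi$ is a fixed cut-off function of $T^{-1}\log r_+$, equal to 1 for $r_+\ge e^{-T}$ and to 0 for $r_+\le e^{-2T}$.

The new $Q$ is a convex combination of two forms that obey (3.1), plus an error. The error lies between $\pm c_0T^{-1}[\mathrm d^{-1},0,\mathrm d]$, because each of its terms contains a derivative of $\chi$. The same is true for $R$, and the error in $\Delta v$ is at most $c_0T^{-1}\mathrm d$. So the new function is admissible when $T$ is large.

Make the same change near $-1$. Interpolate in the same way from $v$ to $v_\circ$ on the annulus $e^T\le r\le e^{2T}$. Then rescale. ∎

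### c) A Cantor set of leaves

Let $B$ be the open disk of radius 2 about the origin and $B_1$ the closed unit disk. Take $k$ so large that $\delta=2^{-k}$ obeys $2\delta<r_0$, and set

$$f_\pm(w)=\delta w\pm w_0 .$$

The disks $f_\pm(B)$ are disjoint and lie in $\{|w|\le\frac58\}$. For a word $I$ in the letters $\pm$, let $f_I$ denote the corresponding composition. Set

$$G_n=\bigcup_{|I|=n}f_I(B_1),\qquad K_0=\bigcap_nG_n .$$

The set $K_0\subset\mathbb R$ is a Cantor set with dimension $1/k$. From now on $\mathrm d$ is the distance to $K_0$. It obeys $\mathrm d\circ f_\pm=\delta\,\mathrm d$ on $B$, and $\mathrm d\ge\frac38\delta^n$ outside $G_n$.

There is a smooth function $v_0$ on $\mathbb C$ with $\Delta^2v_0>0$ and with $v_0=v_\circ$ outside $B_1$. To find it, choose a smooth, positive, radial function $g$ that equals $3/r$ outside $B_1$ and is such that $g-3/r$ is orthogonal to $1$ and to $r^2$. Add to $v_\circ$ the convolution of $g-3/r$ with the fundamental solution of $\Delta^2$. The convolution vanishes outside $B_1$, because the circular means of a function that is biharmonic on a disk are linear in $r^2$.

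Define $v_n$ inductively by

$$v_{n+1}=\hat v\ \text{ outside }G_1,\qquad v_{n+1}=\delta^3\,v_n\circ f_\pm^{-1}+l_\pm\ \text{ on }f_\pm(B). \tag{3.4}$$

The two formulas agree on their overlap by Lemma 3.2. Each $v_n$ is smooth and has $\Delta^2v_n>0$. Also $v_m=v_n$ outside $G_n$ when $m\ge n$. So there is a limit $v_\infty$ on $\mathbb C-K_0$, and it obeys

$$v_\infty\circ f_\pm=\delta^3v_\infty+(\text{an affine function})\quad\text{on }B. \tag{3.5}$$

**Lemma 3.3**: *The function $v_\infty$ is admissible for $Z=K_0$, with a constant that is independent of $k$. For fixed $k$, for $j\ge2$ and for all $n\le\infty$, one has $|\nabla^jv_n|\le c_j(\mathrm d+\delta^n)^{3-j}$ on $B$. In addition, $\Delta^2v_n\asymp\Delta^2v_{n+1}\asymp\delta^{-n}$ on $G_n$.*

*Proof of Lemma 3.3*: Outside $G_1$ one has $v_\infty=\hat v$, and the ratio of $\mathrm d$ to $\operatorname{dist}(\cdot,\{\pm w_0\})$ lies in $[\frac38,\frac{13}8]$. So (3.1) holds there with a constant that is independent of $k$. Every other point of $\mathbb C-K_0$ is $f_I(w)$ for some word $I$ and some $w\in B_1-G_1$. The first claim now follows from (3.5) and scale invariance, as do the derivative bounds outside $G_n$.

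If $|I|=n$, then on $f_I(B)$ the functions $v_n$ and $v_{n+1}$ differ by affine functions from $\delta^{3n}v_0\circ f_I^{-1}$ and $\delta^{3n}v_1\circ f_I^{-1}$. This gives the remaining claims. ∎

Since the constant in (3.1) is independent of $k$, the $k^{-1}$ terms in Lemma 2.2 can be absorbed when $k$ is large. Fix such a $k$. Constants may depend on it from here on. The result is

$$d\lambda[e^av_\infty],\ \ (dd^c(e^a\Delta v_\infty))^{1,1}\ \ge\ c_0^{-1}e^a\big(\mathrm d^{-1}ds\wedge\vartheta+\mathrm d\;da\wedge*da\big). \tag{3.6}$$

# 4. Proofs of Propositions 1.1–1.3

### a) Proof of Proposition 1.1

*Step 1*: This step constructs $U$. Write $z=x+iy$, and take the double cover of the cylinder $\{y>0\}/\mathbb Z$ that is branched only at $\frac32i$ and is trivial over $\{y<\frac32\}$. It has two sheets, labeled $\pm$, where $y<\frac32$. Its part where $y>\frac32$ is the single cylinder $\{y>\frac32\}/2\mathbb Z$.

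Let $P$ be the part of the cover where $\frac9{10}<y<2$. This is a pair of pants. Let $z_0\in P$ be the branch point, and set $a=k\log y$. The form $da$ vanishes only at $z_0$.

Define $U$ to be the quotient of $P\times B$ by the identifications

$$(z,w)\sim\Gamma_\pm(z,w)=(2z,f_\pm(w))\qquad\text{for }z\text{ on the sheet }\pm\text{ with }y<1. \tag{4.1}$$

The maps $\Gamma_\pm$ are open embeddings. Their domains and images are pairwise disjoint, and their graphs are closed. So $U$ is a Hausdorff manifold.

Pull-back by $\Gamma_\pm$ multiplies $e^a$ by $\delta^{-1}$ and multiplies $ds+i\vartheta$ by $\delta$. Therefore $J$, the form $\mathfrak f=e^{2a}ds\wedge\vartheta$, and the function $\rho=e^a\mathrm d$ all descend to $U$.

If $c<\delta/4$, then $\{\rho\le c\}\subset U$ is the image of the compact set where $\rho\le c$ and $0.95\le y\le1.9$. Let $K=\rho^{-1}(0)$, which is the image of $P\times K_0$. It is a union of $J$-holomorphic curves because $K_0$ is real, and its dimension is $2+1/k$. The area of $G_n$ is $\pi2^n\delta^{2n}$, so the volume of $\{\rho\le c\}$ is at most $c_0c^{2-1/k}$.

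*Step 2*: Call a function $V$ on $P\times B$, or on $P\times(B-K_0)$, a *potential on $U$* if $V-\delta^{-2}\Gamma_\pm^*V$ is affine in $w$. The second $w$-derivatives of such a function descend to $U$. By (2.1), so do $\Delta V$ and $\lambda[V]$.

Fix a function $\chi\ge0$ on $P$ that is supported near $z_0$ and equals $|\tau|^2$ near $z_0$, where $\tau$ is a holomorphic coordinate centered at $z_0$. By (2.2), the form

$$\mathfrak v=d*d(\varepsilon_0\chi-a)=k^{-1}da\wedge*da+\varepsilon_0\,d*d\chi$$

is an area form on $P$ when $\varepsilon_0>0$ is small. It descends to $U$. The function $V_{\mathfrak v}=\frac14(\varepsilon_0\chi|w|^2-t^2)$ obeys $V_{\mathfrak v}=\delta^{-2}\Gamma_\pm^*V_{\mathfrak v}$ exactly, and (2.1) gives

$$d\lambda[V_{\mathfrak v}]=\mathfrak v . \tag{4.2}$$

*Step 3*: Let $\varepsilon\in(0,1)$ and set

$$V_\infty=(e^a+\varepsilon\chi)\,v_\infty,\qquad \lambda=\lambda[V_\infty],\qquad \phi=\Delta V_\infty .$$

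By (3.5), $V_\infty$ is a potential on $U$. By Lemma 3.3, $\phi\asymp\rho$, so $\phi$ extends continuously by zero over $K$. The same lemma gives $|\nabla_w\phi|\le c_0$ and $|D\phi|\le c_0\mathrm d$. These imply the bound on $d\phi\wedge d^c\phi$.

Set $\varpi=\mathrm d^{-1}ds\wedge\vartheta+\mathrm d\,\mathfrak v$. It remains to show that $d\lambda\asymp\varpi$ and $(dd^c\phi)^{1,1}\asymp\varpi$ when $\varepsilon$ is small. The argument is the same for both forms, so consider $d\lambda$.

By Lemmas 2.1 and 3.3, the three entries $A,\mathfrak m,\mathfrak h$ of both $d\lambda[e^av_\infty]$ and $d\lambda[\chi v_\infty]$ are $O(\mathrm d^{-1})$, $O(1)$ and $O(\mathrm d)$. So both forms lie between $\pm c_0\varpi$. This gives the upper bound.

Near $z_0$, Lemma 2.1 shows that $d\lambda[\chi v_\infty]$ differs from $\Delta v_\infty\,d*d\chi$ by a form between $\pm c_0|\tau|\varpi$, since every other term has a factor of $\chi$ or $d\chi$. Moreover $\Delta v_\infty\,d*d\chi\ge c_0^{-1}\mathrm d\,\mathfrak v$ there. With (3.6), this gives

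$$d\lambda\ge\varepsilon\,(c_0^{-1}-c_0|\tau|)\,\varpi$$

near $z_0$, with $c_0$ independent of $\varepsilon$. So the lower bound holds on a neighborhood of $z_0$ that does not depend on $\varepsilon$.

Outside this neighborhood, $da\wedge*da\asymp\mathfrak v$. There (3.6) gives $d\lambda\ge(c_0^{-1}-c_0\varepsilon)\varpi$, which suffices when $\varepsilon$ is small. Fix such an $\varepsilon$. ∎

### b) Proof of Proposition 1.2

Choose a smooth function $\beta(y)$ with values in $[0,1]$, equal to 0 for $y\le1.2$ and to 1 for $y\ge1.8$. Set

$$V_n=(e^a+\varepsilon\chi)\big((1-\beta)v_n+\beta\,v_{n+1}\big).$$

By (3.4), this is a smooth potential on $U$. It equals $V_\infty$ outside $P\times G_n$. On $P\times G_n$, one has $|t|\le\delta^n$, and Lemmas 2.1 and 3.3 give $d\lambda[V_n]=\langle A,\mathfrak m,\mathfrak h\rangle$ with

$$A\asymp\delta^{-n},\qquad |\mathfrak m|\le c_0,\qquad |\mathfrak h|\le c_0\delta^n .$$

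There is therefore a constant $N$, independent of $n$, such that

$$d\lambda[V_n]+N\delta^n\mathfrak v\asymp\delta^{-n}\mathfrak f+\delta^n\mathfrak v\qquad\text{on }P\times G_n .$$

Outside $P\times G_n$, one has $\phi\ge c_0^{-1}\delta^n$, and the left side equals $\omega_\infty+N\delta^n\mathfrak v$. So in both regions the left side is comparable to $\phi_n^{-1}\mathfrak f+\phi_n\mathfrak v$.

Let $g$ be a smooth function equal to 1 on $[0,\kappa/2]$ and to 0 on $[\kappa,\infty)$. Define

$$\lambda_n=\lambda\big[V_n+N\delta^n\,g(\phi)\,V_{\mathfrak v}\big].$$

The bracketed function is a smooth potential on $U$, so $d\lambda_n$ has type 1-1 by Lemma 2.1. Take $n$ so large that $\phi<\kappa/2$ on $P\times G_n$.

Where $\phi\le\kappa/2$, equation (4.2) says that $d\lambda_n$ is the form estimated above. Where $\kappa/2\le\phi\le\kappa$, it differs from $\omega_\infty$ by $O(\delta^n)$ in every $C^j$ norm. Where $\phi\ge\kappa$, one has $\lambda_n=\lambda$. This proves the first two bullets.

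By Lemma 3.3, the $j$'th derivatives of the three entries of $d\lambda_n$ are $O(\phi_n^{-1-j})$, $O(\phi_n^{-j})$ and $O(\phi_n^{1-j})$. The third bullet follows from the formula for the square of $\langle A,\mathfrak m,\mathfrak h\rangle$. ∎

### c) Proof of Proposition 1.3

The proof applies Moser's method [Ms] in the fibers of $P\times B\to P$, at all scales at once.

*Step 1*: Write $\omega_\infty^2=m\,\mathfrak v\wedge ds\wedge dt$. Then $m\asymp1$. By (3.5), the map $(z,w)\mapsto(z,f_\pm w)$ pulls $\omega_\infty$ back to $\delta\,\omega_\infty$. Hence

$$m(z,f_\pm w)=m(z,w)\qquad\text{for } w\in B-K_0 . \tag{4.3}$$

Choose $g_0:\mathbb C\to[0,1]$, smooth and compactly supported in $B$, with $g_0=1$ on $B_1$. Set $b=g_0-g_0\circ f_+^{-1}-g_0\circ f_-^{-1}$. Then $b\ge0$, its support is a compact subset of $B-K_0$, and $\sum_Ib\circ f_I^{-1}=1$ on $B_1-K_0$. Define

$$\bar m(z)=\frac{\int b\,m\;ds\,dt}{\int b\;ds\,dt}.$$

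The function $b\,(m-\bar m)$ has integral zero on each fiber, and $B-K_0$ is connected. A fixed linear right inverse of the divergence thus gives a smooth fiberwise vector field $Y_0$, supported in a fixed compact subset of $B-K_0$, with $\operatorname{div}Y_0=b\,(m-\bar m)$. Set

$$Y(z,w)=\sum_I\delta^{|I|}\,Y_0(z,f_I^{-1}w).$$

At any point at most $c_0$ terms are non-zero, and these have $\delta^{|I|}\asymp\mathrm d$. By (4.3), $\operatorname{div}Y=m-\bar m$ near $K_0$. In addition,

$$|\nabla_z^i\nabla_w^jY|\le c_{ij}\,\mathrm d^{1-j}. \tag{4.4}$$

Near $K_0$, one has $Y(z,f_\pm w)=\delta\,Y(z,w)$. In the regions identified by (4.1), each of $m$, $\bar m$ and $Y$ is $e^{2a}$ times a quantity independent of $z$. It follows that

$$\sigma_*=\bar m\,\mathfrak v\wedge ds\wedge dt\qquad\text{and}\qquad \Theta=\iota_Y(\mathfrak v\wedge ds\wedge dt)$$

descend to a neighborhood of $K$ in $U$. The first is a smooth volume form, and $d\Theta=\omega_\infty^2-\sigma_*$ off $K$.

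*Step 2*: Choose $g=g(\phi)$ with values in $[0,1]$, equal to 1 near $K$ and to 0 where $\phi\ge\kappa'$. Choose it as a slowly varying function of $\log\phi$, so that $|\phi\,g'(\phi)|$ is small and $|\phi^jg^{(j)}(\phi)|\le c_j$, independently of $\kappa'$. For $\nu\in[0,1]$, set

$$\sigma_\nu=\omega_\infty^2-\nu\,d(g\Theta).$$

This is a convex combination of $\omega_\infty^2$ and $\sigma_*$, plus the term $-\nu\,dg\wedge\Theta$. That term is small by (4.4). So the $\sigma_\nu$ are uniformly positive. The form $\sigma_1$ equals $\sigma_*$ near $K$, and so it is smooth on $U$.

Define $Z_\nu$ by $\iota_{Z_\nu}\sigma_\nu=g\Theta$. This vector field is tangent to the fibers and obeys (4.4). Its flow $\Phi_\nu$ is therefore defined on $U-K$ for $\nu\in[0,1]$, and it changes $\mathrm d$ by at most a bounded factor. Differentiation in $\nu$ shows that $\Phi_\nu^*\sigma_\nu=\omega_\infty^2$.

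Set $\Psi=\Phi_1^{-1}$ and $\lambda'=\Psi^*\lambda$. Then $\omega'=d\lambda'$ obeys $\omega'^2=\sigma_1$. The map $\Psi$ is a diffeomorphism of $W-K$, so the third bullet holds.

*Step 3*: Write $\Psi(z,w)=(z,\Psi_z(w))$. By (4.4) and Gronwall's inequality,

$$|\nabla_z^i\nabla_w^j(\Psi_z(w)-w)|\le c_{ij}\,\mathrm d^{1-j},\qquad \det\nabla_w\Psi_z\asymp1 .$$

The form $\lambda$ is bounded by (2.1) and Lemma 3.3, so $\lambda'$ is bounded. In the coordinates $(z,s,t)$, the coefficients of $\omega'$ obey the following estimates:

- The $ds\wedge dt$ coefficient is comparable to $\mathrm d^{-1}$, and its gradient is $O(\mathrm d^{-2})$.
- The mixed coefficients are $O(1)$, and their gradients are $O(\mathrm d^{-1})$.
- The horizontal coefficient is $O(\mathrm d)$.

Thus $|\omega'|\asymp\phi^{-1}$. Let $H$ be the $\omega'$-orthogonal complement of the fibers. It is the graph of a homomorphism from $TP$ to $\mathbb C$ whose norm is $O(\mathrm d)$ and whose gradient is $O(1)$.

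Define $J'$ on $U-K$ to agree with $J$ on the fibers and to be the lift to $H$ of the complex structure of $P$. The form $\omega'$ is positive on the fibers, and it is positive on $H$ because $\omega'^2>0$. So $J'$ is compatible with $\omega'$.

Where $\phi\ge\kappa'$, one has $\omega'=\omega_\infty$. There $H$ is $J$-invariant, and so $J'=J$. Finally, $J$ is given by the same recipe with the plane field $\ker(ds)\cap\ker(\vartheta)$ in place of $H$, and this plane field has slope $O(|t|)$ with bounded gradient. Hence

$$|J'-J|\le c_0\phi,\qquad |\nabla(J'-J)|\le c_0\qquad\text{on }W-K .$$

Setting $J'=J$ on $K$ gives a Lipschitz almost complex structure with $|J'-J|\le c_0\kappa'$. ∎
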